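# The conjugacy problem for automorphisms of right-angled Artin groups is unsolvable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $n$ and $m$, the conjugacy problem is unsolvable in $\mathrm{Aut}(F_n\times\mathbb Z^m)$ and in $\mathrm{Out}(F_n\times\mathbb Z^m)$. This holds already for automorphisms of linear growth. The isomorphism problem for the mapping tori $(F_n\times\mathbb Z^m)\rtimes\mathbb Z$ is also unsolvable.

## 1. Introduction

The outer automorphism groups of right-angled Artin groups (RAAGs) interpolate between $\mathrm{Out}(F_n)$ and $\mathrm{GL}_m(\mathbb Z)$. Charney and Vogtmann [CV] ask how far the good behaviour of these two extremes extends to the whole family.

Much of it does. For every RAAG $A$, the group $\mathrm{Out}(A)$ is residually finite [CV, Mn], satisfies the Tits alternative ([CV] for homogeneous graphs, [Ho] in general), and acts properly on a contractible Outer space [BCV]. Its word problem is solvable in polynomial time [HLM], and the orbit problem for its action on conjugacy classes of $A$ is solvable [Da].

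The known results on the conjugacy problem are also positive.

* It is solvable in $\mathrm{GL}_m(\mathbb Z)$, and in arithmetic groups generally [GS].
* For $\mathrm{Out}(F_n)$ it is a well-known open problem [BV, Question 27]. The solved cases include $n=3$ [DFMT], Dehn twists [CL], all outer automorphisms of linear growth [KLV], and unipotent outer automorphisms of polynomial growth [FH].
* It was recently solved for Dehn twists of free products of free abelian groups [WKS].

The known negative results nearby concern specially chosen subgroups or extensions [Mh, Br, BMV]. To my knowledge, no RAAG was known whose automorphism group or outer automorphism group has unsolvable conjugacy problem. We show that the direct product of the two extreme cases is an example.

**Theorem A.** *There are $n_0,m_0$ such that, for all $n\ge n_0$ and $m\geq m_0$, the RAAG $A=F_n\times\mathbb Z^m$ has the following properties.*

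1. *The conjugacy problem is unsolvable in $\mathrm{Aut}(A)$ and in $\mathrm{Out}(A)$.*
2. *The isomorphism problem is unsolvable for the groups $A\rtimes\mathbb Z$.*

The defining graph of $A$ is homogeneous in the sense of [CV]. Theorem A follows by taking $S$ non-recursive in the next statement.

**Theorem B.** *Let $S\subseteq\mathbb N$ be recursively enumerable. For all sufficiently large $n$ and $m$, the group $A=F_n\times\mathbb Z^m$ has an automorphism $\Phi$ and a computable sequence of automorphisms $\Phi_k$ such that the following are equivalent:*

1. *$k\in S$;*
2. *$\Phi_k$ is conjugate to $\Phi$ in $\mathrm{Aut}(A)$;*
3. *$\Phi_k$ is conjugate to $\Phi$ in $\mathrm{Out}(A)$;*
4. *$A\rtimes_{\Phi_k}\mathbb Z\cong A\rtimes_\Phi\mathbb Z$.*

*If (4) is omitted, these automorphisms can be chosen to have linear growth, to induce one and the same automorphism of $F_n$, and to have order dividing $12$ on $\mathbb Z^m$.*

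Automorphisms are specified by the images of generators. Since $\mathrm{Aut}(A)$ is finitely generated, this description can be converted by enumeration into a word in its generators.

The last sentence of Theorem B shows that the unsolvability comes from the interaction of the two factors. The theorem does not decide the conjugacy problem for $\mathrm{Out}(F_n)$ itself. It does give centreless examples.

**Corollary C.** *If $A$ is as in Theorem A and $A'$ is any RAAG, then the conjugacy problem is unsolvable in $\mathrm{Aut}(A*A')$ and in $\mathrm{Out}(A*A')$.*

**Outline.** Section 2 describes two homomorphisms $f_2,f_3$ from finite-index subgroups of $\mathrm{PSL}_2(\mathbb Z)$ onto $\mathrm{PSL}_2(\mathbb Z)$. On a suitable normal subgroup they act like division by two primes of the Eisenstein integers. In Section 3 we use equations in $f_2$ and $f_3$ to simulate two-counter machines.

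In Sections 4 and 5 we construct an automorphism $\varphi$ of a free group whose centralizer realizes $f_2$ and $f_3$ on the eigenspaces of $\varphi$ in cohomology. Solving the equations becomes an orbit problem for this centralizer on sublattices of $\mathbb Z^n$. Section 6 converts that orbit problem into conjugacy in $\mathrm{Out}(F_n\times\mathbb Z^m)$.

**Sources of ideas.** Encoding counters by prime valuations goes back to Minsky [Ms] and Conway [Co]. Conjugates indexed by lattice points were used by Aanderaa and Cohen [AC]. Section 4 is in the spirit of earlier work on Dehn twists and their roots [CL, KLV, AM]. The representations in Section 5 are specializations of the Gassner representation, that is, classical hypergeometric monodromy.

Carvalho [Ca] recently proved undecidability results for arbitrary virtual endomorphisms of free groups. We do not use them, because we must work with the two particular maps that our centralizer provides.

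## 2. Two virtual endomorphisms of the modular group

Let $G=\mathrm{PSL}_2(\mathbb Z)\subset \mathrm{PGL}_2(\mathbb C)$, and put
$$T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad U=\begin{pmatrix}1&0\\-1&1\end{pmatrix},\quad V_2=TU=\begin{pmatrix}0&1\\-1&1\end{pmatrix},\quad V_3=TUT=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Throughout, $d\in\{2,3\}$. Let $G_d$ be the image in $G$ of the congruence subgroup $\Gamma_0(d)$. It has index $d+1$. We use the classical presentations
$$G=\langle T,U\mid TUT=UTU,\ (TU)^3=1\rangle,\qquad G_d=\langle T,U^d\mid (TU^d)^d=1\rangle .$$
In $G$, the element $V_d$ has order $6/d$ and $TV_d$ has order $d$. Hence there is a surjective homomorphism
$$f_d\colon G_d\to G,\qquad T\mapsto T,\quad U^d\mapsto V_d .$$

Let $\eta=e^{\pi i/3}$, $\Lambda=\mathbb Z[\eta]$ and $\alpha_d=1-\eta^d$. The elements $\alpha_2$ and $\alpha_3=2$ are primes of $\Lambda$, and $\Lambda/\alpha_d\Lambda$ is the field with $d+1$ elements.

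Let $G$ act on $\mathbb C$ by
$$T\cdot z=\eta z,\qquad U\cdot z=\eta z+1-\eta .$$
Using $\eta-\eta^2=1$, one checks the relations of $G$ and finds
$$U^d\cdot z=\eta^dz+\alpha_d,\qquad V_d\cdot z=\eta^dz+1. \tag{2.1}$$
The image of this action is $\Lambda\rtimes\langle\eta\rangle$. This is the Euclidean $(2,3,6)$ triangle group, with standard rotations $V_3$, $V_2$ and $T=V_2^{-1}V_3$. So the kernel $N$ of the action is the normal closure of $T^6$.

A **loop at** $z\in\Lambda$ is an element $gT^6g^{-1}$ with $g\in G$ and $g\cdot0=z$. Loops generate $N$. Let $\mathbb Z^{(\Lambda)}$ be the group of finitely supported functions $\Lambda\to\mathbb Z$.

**Lemma 2.1.**

(a) $N\subset G_d$ and $f_d^{-1}(N)=N$.

(b) A loop at $z$ is conjugate in $G_d$ to $T^6$ if $z\in\alpha_d\Lambda$, and to $U^6$ otherwise.

(c) The map $f_d$ sends the set of loops at $\alpha_dz$ onto the set of loops at $z$. It kills all loops at points outside $\alpha_d\Lambda$.

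(d) There is a homomorphism $\nu\colon N\to\mathbb Z^{(\Lambda)}$ sending each loop at $z$ to the indicator function of $z$.

*Proof.* By (2.1), the identity
$$g\cdot(\alpha_dz)=\alpha_d\,(f_d(g)\cdot z) \tag{2.2}$$
holds for the generators of $G_d$, and hence for all $g\in G_d$. So the image of $G_d$ in $\Lambda\rtimes\langle\eta\rangle$ is $\alpha_d\Lambda\rtimes\langle\eta\rangle$. This has index $d+1=[G:G_d]$. Therefore
$$G_d=\{g\in G: g\cdot 0\in\alpha_d\Lambda\}\supset N.$$
Together with (2.2), this gives (a) and the first case of (b).

Suppose that $g\cdot0\notin\alpha_d\Lambda$. The group $\langle\eta\rangle$ is transitive on the nonzero elements of $\Lambda/\alpha_d\Lambda$, so $g\cdot0=\gamma\cdot1=\gamma V_3\cdot0$ for some $\gamma\in G_d$. The stabilizer of $0$ is $N\langle T\rangle$. Hence $g=\gamma'V_3T^j$ with $\gamma'\in G_d$. Since $V_3TV_3^{-1}=U$, this proves the second case of (b).

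Part (c) follows from (b), (2.2), the surjectivity of $f_d$, and the equality $f_d(U^6)=V_d^{6/d}=1$.

For (d), note that $N$ is torsion-free, since $\langle V_2\rangle$ and $\langle V_3\rangle$ act faithfully on $\mathbb C$. Thus $N=\pi_1(N\backslash\mathbb H^2)$, where the action on the upper half-plane is the usual one. Filling in the cusps of this surface gives the universal cover of the $(2,3,6)$ orbifold, which is a plane. The cusps are indexed by $N\backslash G/\langle T\rangle=\Lambda$, and a loop at $z$ is freely homotopic to a small circle around the cusp $z$. Let $\nu$ record the winding numbers around the cusps. ∎

For $\rho\in\Lambda$, choose $g_\rho\in G$ acting as translation by $\rho$, with $g_0=1$. For $X\in g_\rho G_dg_\rho^{-1}$ put
$$f_{d,\rho}(X)=f_d(g_\rho^{-1}Xg_\rho).$$
This map sends the loops at $\alpha_dz+\rho$ onto the loops at $z$, and it kills the loops at points outside $\alpha_d\Lambda+\rho$. Consequently
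$$\nu(f_{d,\rho}(X))(z)=\nu(X)(\alpha_dz+\rho)\qquad(X\in N). \tag{2.3}$$

## 3. An unsolvable system of equations

A **system** consists of finitely many variables $X_v$, some of which are designated as *inputs*, and finitely many equations
$$f_d(g^{-1}X_vg)=X_{v'}\qquad(d\in\{2,3\},\ g\in G).$$
We denote this equation by $e=(d,g,v,v')$. It includes the requirement that $g^{-1}X_vg\in G_d$. Every variable is assumed to occur in some equation.

An **input** $C$ assigns an element $C_v\in N$ to each input variable. A *solution with input $C$* is a solution in which $X_v=C_v$ for these variables.

**Proposition 3.1.** *For every recursively enumerable $S\subseteq \mathbb N$ there are a system and a computable sequence of inputs $C(k)$ such that:*

(a) *if $k\in S$, there is a solution with input $C(k)$ and all values in $N$;*

(b) *if there is a solution in $G$ with input $C(k)$, then $k\in S$.*

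### Reversible counter machines

A *counter machine* has finitely many states, including an initial state $q_0$, and finitely many counters with values in $\mathbb N$. It has finitely many instructions $(q,\mathrm{op},q')$, each moving from state $q$ to state $q'$. There are three kinds of operation:

* $+_i$ increases counter $i$ by one;
* $-_i$ applies only if counter $i$ is positive, and decreases it by one;
* $Z_i$ applies only if counter $i$ is zero, and changes no counter.

The machine is *deterministic* if at most one instruction applies to each configuration. It *halts* when none applies. We call it *reversible* if, in addition, each configuration can result from at most one instruction, and no instruction ends at $q_0$. A run of a reversible machine starting in state $q_0$ never repeats a configuration.

The following lemma is essentially due to Morita [Mo], using ideas of Minsky [Ms] and Bennett [Be]. We include a proof in the form we need.

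**Lemma 3.2.** *There is a reversible machine with two counters that halts from $(q_0;2^k,0)$ if and only if $k\in S$.*

*Proof.* For $p\geq1$ and counters $x,y$, consider the instructions
$$(\mathrm{in},Z_y,r_0),\quad (r_p,+_y,r_0),\quad (r_j,-_x,r_{j+1}),\quad (r_j,Z_x,\mathrm{out}_j)\qquad(0\le j<p).$$
They form a reversible machine. It takes $(x,y)=(pa+j,0)$ in state $\mathrm{in}$ to $(0,a)$ in state $\mathrm{out}_j$. Follow each exit by a copy of the case $p=1$ with $x$ and $y$ interchanged.

The result is a *divider by $p$*. It has one entrance and $p$ exits, and takes $(pa+j,0)$ to $(a,0)$ at exit $j$. Running it backwards gives a *multiplier by $p$*, with $p$ entrances and one exit. Within either subroutine, no instruction ends at an entrance or leaves an exit.

By [Ms], some deterministic counter machine halts from $(q_0;k,0,\dots,0)$ exactly when $k\in S$. We may assume that no instruction ends at $q_0$. Add two new counters. Whenever $p\ge2$ instructions end at a state $q$, redirect them to the $p$ entrances of a fresh multiplier by $p$ on the new counters, with exit $q$. The resulting machine is reversible and has the same halting behaviour.

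We now encode its counters $c_1,c_2,\dots$ by $x=\prod p_i^{c_i}$ and $y=0$, where $2=p_1<p_2<\cdots$ are primes. By reversibility, two instructions leaving the same state must have operations $Z_i$ and $-_i$ for a single $i$. Two instructions ending at the same state must have operations $Z_i$ and $+_i$.

Make each state that is left by $Z_i$ or $-_i$ the entrance of a divider by $p_i$. Make each state that is entered by $Z_i$ or $+_i$ the exit of a multiplier by $p_i$. Then replace the old instructions by the following identifications.

* For $(q,+_i,q')$, identify $q$ with entrance $0$ of the multiplier at $q'$.
* For $(q,-_i,q')$, identify exit $0$ of the divider at $q$ with $q'$.
* For $(q,Z_i,q')$, identify exit $j$ of the divider at $q$ with entrance $j$ of the multiplier at $q'$, for $0<j<p_i$.

This two-counter machine is reversible, simulates the previous one, and halts exactly when it does. ∎

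### Proof of Proposition 3.1

Take the machine of Lemma 3.2 and label its counters by $d=2,3$. Represent the configuration $(q;a,b)$ by $(q,z)$, where $z=\alpha_2^a\alpha_3^b$. Then $+_d$ multiplies $z$ by $\alpha_d$, the operation $-_d$ divides $z$ by $\alpha_d$, and $Z_d$ tests that $z\notin\alpha_d\Lambda$.

Introduce a variable $X_*$, and variables $X_q,X_q'$ for each state $q$. Impose the equations
$$f_{2,0}(X'_q)=X_q,\qquad f_{2,1}(X'_q)=X_* \tag{3.1}$$
for each state, together with
$$\begin{aligned}
X_q&=f_{d,0}(X_{q'}) &&\text{for each instruction }(q,+_d,q'),\\
f_{d,0}(X_q)&=X_{q'} &&\text{for each instruction }(q,-_d,q'),\\
f_{d,\rho}(X_q)&=f_{d,\rho}(X_{q'})&&\text{for each instruction }(q,Z_d,q').
\end{aligned}\tag{3.2}$$
In the last line, $\rho$ runs over representatives of the nonzero classes modulo $\alpha_d$. Each such equality is written as two equations using a fresh variable.

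The input $C(k)$ sets $X_*=1$ and sets $X_{q_0}$ equal to a loop $\gamma_0$ at $z_0=\alpha_2^{2^k}$. Such a loop is computable from $k$.

*Proof of (b).* Suppose there is a solution. By (3.1) and Lemma 2.1(a), all $X'_q$ and all $X_q$ lie in $N$. The function $h(q,z)=\nu(X_q)(z)$ has finite support, and $h(q_0,z_0)=1$.

By (2.3) and (3.2), a step of the machine does not change the value of $h$. So the run from $(q_0,z_0)$ stays in a finite set. It never repeats a configuration, so it halts, and $k\in S$.

*Proof of (a).* Let $(q_j,z_j)$, $0\le j\le J$, be the halting run. Starting from $\gamma_0$, use Lemma 2.1(c) to choose loops $\gamma_j$ at $z_j$ such that
$$\gamma_j=f_d(\gamma_{j+1}),\qquad f_d(\gamma_j)=\gamma_{j+1},\qquad\text{or}\qquad \gamma_j=\gamma_{j+1},$$
according as the step from time $j$ is $+_d$, $-_d$ or $Z_d$. Put
$$X_q=\prod_{j:\ q_j=q}\gamma_j,$$
with the factors in increasing order of $j$. Then $X_{q_0}=\gamma_0$.

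Consider an equation in (3.2), belonging to an instruction $I$ from $q$ to $q'$. Expand both sides and delete the factors killed by the maps $f_{d,\rho}$. The remaining factors on the left are indexed by the times at which $I$ applies. Those on the right are indexed by the times whose configuration can result from $I$. In the third line of (3.2), both sets of times are further restricted by $z_j\equiv\rho \pmod{\alpha_d}$.

The run is complete and the machine is reversible, so $j\mapsto j+1$ is an order-preserving bijection between these two sets of times. Corresponding factors are equal by the choice of the $\gamma_j$. Hence (3.2) holds.

Finally, obtain $X_q'$ from $X_q$ by replacing each factor $\gamma_j$ with an $f_2$-preimage that is a loop at $\alpha_2z_j$. The map $f_{2,1}$ kills these loops, so (3.1) holds. All values lie in $N$. ∎

## 4. An automorphism of a free group and its centralizer

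Fix a system and an integer $\ell\ge0$. The role of $\ell$ is only to adjust the rank. We define free groups called **blocks**, each with distinguished **peripheral elements**.

* For each variable $v$, the block $B_v$ has basis $a_v,b_v$ and peripheral element $[a_v,b_v]$.
* For each equation $e$, the block $B_e$ has basis $x_1,x_2,x_3$ (depending on $e$) and peripheral elements $x_1$, $x_2$, $x_3$, $x_1x_2x_3$.

These are the fundamental groups of a one-holed torus and a four-holed sphere, with their boundary elements. List the peripheral elements of all blocks as $u_1,\dots,u_r$, and let $Y_j$ be a free group of rank $j$. With $t$ of order $12$, put
$$E_0=(\langle t\rangle\times F_\ell)*\mathop{\ast}_{\text{blocks}}B,\qquad E=E_0*Y_1*\dots*Y_r .$$

Define $\chi\colon E\to\mathbb Z/12$ as follows. It sends $t$ to $1$, and it kills $F_\ell$, all $B_v$ and all $Y_j$. On $B_e$, where $e=(d,g,v,v')$, it is given by
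$$(\chi(x_1),\chi(x_2),\chi(x_3))=\begin{cases}(-1,1,7)&\text{if }d=2,\\(-1,1,5)&\text{if }d=3.\end{cases}$$
Let $F=\ker\chi$ and $R=F\cap E_0$. By the Kurosh theorem and an Euler characteristic count, $F$ is free of rank $n_0+\ell$. Here $n_0$ is $12$ times the sum of the ranks of the blocks and the $Y_j$.

Let $D\in\mathrm{Aut}(E)$ be the identity on $E_0$, and let $D(y)=u_j^{12}yu_j^{-12}$ for $y\in Y_j$. Define $\varphi\in \mathrm{Aut}(F)$ by
$$\varphi(f)=tD(f)t^{-1}.$$
Then $\varphi^{12}=D^{12}|_F$, so $\varphi$ has linear growth.

The group $F$ is generated by $R$ and the subgroups $t^iY_jt^{-i}$. On each of these, $D$ acts as conjugation by an element of $F$. Therefore $\varphi$ acts on $H_1(F)$ as conjugation by $t$ does. In particular $\varphi_*^{12}=1$.

Call an automorphism of a block **pure** if it sends each peripheral element to a conjugate of itself.

**Lemma 4.1.** *Let a pure automorphism $\theta_B$ be given for each block $B$. These extend to an automorphism of $E$ that preserves $\chi$, fixes $F_\ell$ pointwise, and restricts to an automorphism of $F$ commuting with $\varphi$.*

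*Proof.* For $u_j\in B$, write $\theta_B(u_j)=h_ju_jh_j^{-1}$ with $h_j\in B$. Extend by the identity on $\langle t\rangle\times F_\ell$ and by conjugation by $h_j$ on $Y_j$. The extension preserves $\chi$ and fixes $t$. It commutes with $D$, because the two composites agree on $E_0$ and both act on $Y_j$ as conjugation by $h_ju_j^{12}$. ∎

**Lemma 4.2.** *Suppose that $\Psi\in\mathrm{Aut}(F)$ commutes with $\varphi$ in $\mathrm{Out}(F)$. After composing $\Psi$ with an inner automorphism of $F$, there is $\theta\in\mathrm{Aut}(E_0)$ such that:*

(a) *$\chi\circ\theta=\chi$ and $\theta|_R=\Psi|_R$;*

(b) *for each block $B$ there are $h_B\in E_0$ and $\theta_B\in\mathrm{Aut}(B)$ with $\theta(x)=h_B\theta_B(x)h_B^{-1}$ for all $x\in B$;*

(c) *$\theta_{B_e}$ is pure for each equation $e$.*

*Proof.* We show that automorphisms of the mapping torus of $\varphi$ preserve a certain splitting.

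*Step 1: the splitting.* Let $M=E\rtimes\langle s\rangle$, where $s$ has infinite order and acts by $D$. For $j\geq1$ put $E_j=\langle u_j\rangle*Y_j$. Then $M$ is the fundamental group of a star-shaped graph of groups. The central vertex group is $E_0\times\langle s\rangle$, the leaf groups are $E_j\times\langle u_j^{-12}s\rangle$, and the edge groups are $\langle u_j,s\rangle\cong\mathbb Z^2$.

Let $\mathcal T$ be the Bass–Serre tree, and let $o$ be the vertex fixed by $E_0\times\langle s\rangle$. The stabilizer $M_x$ of a vertex $x$ has infinite cyclic centre $Z_x$. The quotient $M_x/Z_x$ is isomorphic to exactly one of $E_0,\dots,E_r$, since $E_0$ has torsion and $E_j$ is free of rank $j+1$ for $j\ge1$. Call the corresponding index the *type* of $x$.

The subgroups $\langle u_j\rangle$ form a malnormal family in $E_0$, and $\langle u_j\rangle$ is malnormal in $E_j$. So the stabilizers of two distinct edges at $x$ intersect in $Z_x$. Also $Z_x\cap Z_y=1$ for adjacent vertices $x,y$. Hence pointwise stabilizers of segments of length $2$ are cyclic, and those of segments of length $3$ are trivial.

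The mapping torus of $\varphi$ is the normal subgroup
$$H=\langle F,ts\rangle=\{gs^k: g\in E,\ \chi(g)\equiv k \bmod 12\}$$
of index $12$ in $M$. We have $M=HZ_x$ for every vertex $x$. So $H$ has the same orbits on $\mathcal T$ as $M$. Moreover, $H_x=H\cap M_x$ has centre $H\cap Z_x$, with quotient $M_x/Z_x$.

*Step 2: the splitting is canonical.* Let $1\ne h\in H$. If $h$ is hyperbolic, its centralizer acts faithfully by translations on its axis, and so is cyclic. If $h$ is elliptic, its fixed subtree is bounded, so its centralizer fixes a vertex.

Each $H_x$ is nonabelian, so it fixes no vertex other than $x$. It is therefore the centralizer in $H$ of any nontrivial element of $H\cap Z_x$. Thus the groups $H_x$ are exactly the maximal nonabelian centralizers of nontrivial elements of $H$. Distinct vertices $x,y$ are adjacent exactly when $H_x\cap H_y$ is noncyclic. It follows that every automorphism of $H$ induces a type-preserving automorphism of $\mathcal T$.

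*Step 3: definition of $\theta$.* Choose $w\in F$ such that $\Psi\varphi\Psi^{-1}(f)=w\varphi(f)w^{-1}$ for all $f\in F$. Extend $\Psi$ to $H$ by $ts\mapsto wts$. This extension preserves the exponent of $s$.

Since $ts$ fixes $o$, the group $F$ is transitive on the vertices of type $0$. After composing with conjugation by an element of $F$, we may therefore assume that the extension preserves $H_o$. It then induces an automorphism $\theta$ of $H_o/\langle s^{12}\rangle\cong E_0$, where the isomorphism is $gs^k\mapsto g$. Part (a) follows because $\chi(g)\equiv k$ on $H_o$ and $R=F\cap H_o$.

The stabilizers in $H$ of the edges from $o$ to vertices of type $j$ project onto the conjugates of $\langle u_j\rangle$. Hence $\theta(u_j)$ is conjugate to $u_j^{\pm1}$.

*Step 4: the blocks.* We use the standard fact that the fundamental group of a compact hyperbolic surface is freely indecomposable relative to its boundary. That is, if it acts on a tree with trivial edge stabilizers and all boundary elements are elliptic, then it fixes a point [GL, §5.1].

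Apply this to the action of a block $B$, through $\theta$, on the Bass–Serre tree of the free product defining $E_0$. We find that $\theta(B)$ lies in a conjugate of a factor. That factor is $B$, because $\theta(B)$ contains a conjugate of a peripheral element of $B$. The same argument applies to $\theta^{-1}$. Since $B$ is malnormal, $\theta(B)$ equals a conjugate of $B$. This proves (b).

By malnormality again, $\theta_B(u_j)$ is conjugate in $B$ to $u_j^{\pm1}$ whenever $u_j\in B$. If $B=B_e$, then $\chi(u_j)$ is a unit modulo $12$, so $\chi(u_j)\neq-\chi(u_j)$. By (a), the exponent is $+1$. This proves (c). ∎

## 5. The action on cohomology

Let $\zeta=e^{\pi i/6}$ and $\omega=\zeta^4$. The set
$$\Xi=\{1,-1,\omega,i,\eta,\zeta\}$$
contains one root of unity of each order dividing $12$. Put $\xi_2=i$ and $\xi_3=\omega$.

For $\xi\in\Xi$ and a subgroup $P\le E$, let $\mathcal H_\xi(P)=H^1(P;\mathbb Q(\xi))$, where $g\in P$ acts as multiplication by $\xi^{\chi(g)}$. A cocycle satisfies $c(gh)=c(g)+\xi^{\chi(g)}c(h)$, and hence
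$$c(hxh^{-1})=\xi^{\chi(h)}c(x)+(1-\xi^{\chi(x)})c(h). \tag{5.1}$$
The last term is a coboundary as a function of $x$. So conjugation acts on cohomology by a scalar.

By transfer, restriction to $F$ gives an identification
$$\mathcal H_\xi(E)=\{c\in\mathrm{Hom}(F,\mathbb Q(\xi)): c\circ\varphi=\xi c\}. \tag{5.2}$$
Likewise, restriction embeds $\mathcal H_\xi(E_0)$ in $\mathrm{Hom}(R,\mathbb Q(\xi))$.

We write cohomology classes of blocks as row vectors. Pullback $c\mapsto c\circ\beta$ by a $\chi$-preserving automorphism $\beta$ is then right multiplication by a matrix, and this matrix depends homomorphically on $\beta$.

On $\mathcal H_\xi(B_v)$ we use the coordinates $(c(a_v),c(b_v))$. An automorphism of $B_v$ acts by its abelianization matrix in $\mathrm{GL}_2(\mathbb Z)$, which is *the same for every $\xi$*. By Nielsen's theorem, every matrix in $\mathrm{SL}_2(\mathbb Z)$ comes from a pure automorphism.

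On the blocks $B_e$, the actions for two different values of $\xi$ are related by $f_d$. To state this, note that each $X\in N$ has a unique lift $\widetilde X\in\mathrm{SL}_2(\mathbb Z)$ congruent to the identity modulo $6$. Square brackets denote classes in $\mathrm{PGL}_2(\mathbb C)$.

**Lemma 5.1.** *Let $e=(d,g,v,v')$. The spaces $\mathcal H_{\xi_d}(B_e)$ and $\mathcal H_\zeta(B_e)$ are two-dimensional. They have coordinates in which the respective matrices $\sigma(\beta)$ and $\tau(\beta)$ of pure automorphisms $\beta$ satisfy the following.*

(a) *For every pure $\beta$, we have $[\sigma(\beta)]\in G_d$ and $[\tau(\beta)]=f_d([\sigma(\beta)])$.*

(b) *For every $X\in N$ there is a pure $\beta$ with $\sigma(\beta)=\widetilde X$ and $\tau(\beta)=\widetilde{f_d(X)}$.*

*Proof.* Let $\beta_1$ fix $x_3$ and send $x_j\mapsto(x_1x_2)x_j(x_1x_2)^{-1}$ for $j=1,2$. Let $\beta_2$ fix $x_1$ and send $x_j\mapsto (x_2x_3)x_j(x_2x_3)^{-1}$ for $j=2,3$.

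By Artin's theorem [Ar], the pure automorphisms fixing $x_1x_2x_3$ form the pure braid group on three strands. That group is generated by $\beta_1$, $\beta_2$ and the full twist, which acts as an inner automorphism. So the group of all pure automorphisms is generated by $\beta_1$, $\beta_2$ and the inner automorphisms.

For $\xi\in\{\xi_d,\zeta\}$, write the multipliers $\xi^{\chi(x_j)}$ as $p^{-1},p,q$, where $p=\xi$. None of them is $1$. A cocycle $c$ is the same thing as an affine action $x\cdot z=\xi^{\chi(x)}z+c(x)$. Such an action is freely specified by the fixed points $z_1,z_2,z_3$ of $x_1,x_2,x_3$. Adding a coboundary translates these three points simultaneously. Thus
$$(s_1,s_2)=\big((1-p^{-1})(z_2-z_1),\ z_3-z_2\big)$$
are coordinates on $\mathcal H_\xi(B_e)$.

Pullback by $\beta_1$ applies $x_1x_2$ to $z_1$ and $z_2$, and $x_1x_2$ is translation by $-s_1$. Pullback by $\beta_2$ applies $x_2x_3$ to $z_2$ and $z_3$. This map has multiplier $pq$ and moves $z_2$ by $p(1-q)s_2$. The matrices are therefore
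$$\beta_1\mapsto T,\qquad \beta_2\mapsto\begin{pmatrix}1&0\\ \kappa&\lambda\end{pmatrix},\qquad \kappa=(p-1)(1-q),\quad\lambda=pq .$$
The values in our four cases are as follows.

| $d$ | $\xi=p$ | $q$ | $\kappa$ | $\lambda$ |
|---|---|---|---|---|
| $2$ | $i$ | $-i$ | $-2$ | $1$ |
| $3$ | $\omega$ | $\omega^2$ | $-3$ | $1$ |
| $2$ | $\zeta$ | $-\zeta$ | $\omega$ | $\omega^2$ |
| $3$ | $\zeta$ | $\zeta^5$ | $i$ | $-1$ |

The first two rows give $\sigma(\beta_1)=T$ and $\sigma(\beta_2)=U^d$.

For $\xi=\zeta$, change coordinates by $J=\left(\begin{smallmatrix}1&1/\kappa\\0&1\end{smallmatrix}\right)$, which commutes with $T$. This gives
$$\tau(\beta_1)=T,\qquad\tau(\beta_2)=J^{-1}\begin{pmatrix}1&0\\ \kappa&\lambda\end{pmatrix}J=\begin{pmatrix}0&-\lambda/\kappa\\ \kappa&1+\lambda\end{pmatrix}=-\kappa V_d .$$
Inner automorphisms act by scalars, so (a) follows.

The matrix $\tau(\beta_2)$ has the distinct eigenvalues $1$ and $\lambda$, so $\tau(\beta_2)^{6/d}=I$. By Lemma 2.1(b), any $X\in N$ is a product of $G_d$-conjugates of $T^{\pm6}$ and $U^{\pm6}$. Let $\beta$ be a corresponding product of $\langle\beta_1,\beta_2\rangle$-conjugates of $\beta_1^{\pm6}$ and $\beta_2^{\pm6/d}$.

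Both $\sigma(\beta)$ and $\tau(\beta)$ are then products of $\mathrm{SL}_2(\mathbb Z)$-conjugates of $T^{\pm6}$ and $U^{\pm6}$. So they lie in $\mathrm{SL}_2(\mathbb Z)$ and are congruent to $I$ modulo $6$. Their projective classes are $X$ and $f_d(X)$. This proves (b). ∎

### Encoding the system in a sublattice

For $c\in\mathcal H_\xi(E)$, write $c_v$ and $c_e$ for its restrictions to the blocks. Since $E$ is a free product, these restrictions can be prescribed arbitrarily and independently, even if $c$ is required to vanish on $F_\ell$.

For each $g\in G$ occurring in an equation, fix a lift $\hat g\in \mathrm{SL}_2(\mathbb Z)$. Put
$$w_1=(1,0),\qquad w_{-1}=(0,1),\qquad w_\eta=(1,1).$$
Given an input $C$, let $W_\xi(C)\subseteq\mathcal H_\xi(E)$ consist of the classes that vanish on $F_\ell$ and satisfy the following conditions.

* If $\xi=\xi_d$: $\ c_e=c_v\hat g$ for every equation $e=(d,g,v,v')$ with this value of $d$.
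* If $\xi=\zeta$: $\ c_e=c_{v'}$ for every equation $e=(d,g,v,v')$.
* If $\xi\in\{1,-1,\eta\}$: $\ c_v$ is a multiple of $w_\xi\widetilde C_v$ for every input variable $v$.

The dimension of $W_\xi(C)$ depends on neither $C$ nor $\ell$. Using (5.2), define
$$L(C)=\{h\in H_1(F;\mathbb Z): c(h)=0\text{ for all }\xi\in\Xi\text{ and }c\in W_\xi(C)\}.$$
This is a $\varphi_*$-invariant direct summand of $H_1(F;\mathbb Z)$. It is computable from $C$ by linear algebra.

Since $\varphi_*^{12}=1$, the space $H_1(F;\mathbb Q)$ is the direct sum of its cyclotomic components, which are indexed by $\Xi$. The component indexed by $\xi$ is a $\mathbb Q(\xi)$-vector space, and by (5.2) its dual is $\mathcal H_\xi(E)$. This has two consequences. First, $W_\xi(C)$ is the annihilator of $L(C)$ in $\mathcal H_\xi(E)$. Second, the corank of $L(C)$ is
$$m_1=\sum_{\xi\in\Xi}[\mathbb Q(\xi):\mathbb Q]\dim W_\xi(C),$$
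which depends on neither $C$ nor $\ell$.

Let $\mathbf 1$ be the input all of whose values are trivial.

**Proposition 5.2.**

(a) *If the system has a solution in $N$ with input $C$, then some $\Psi\in\mathrm{Aut}(F)$ commuting with $\varphi$ satisfies $\Psi_*L(C)=L(\mathbf 1)$.*

(b) *If some $\Psi\in\mathrm{Aut}(F)$ commuting with $\varphi$ in $\mathrm{Out}(F)$ satisfies $\Psi_*L(C)=L(\mathbf 1)$, then the system has a solution in $G$ with input $C$.*

*Proof.* When $\Psi_*$ commutes with $\varphi_*$, the equality $\Psi_*L(C)=L(\mathbf 1)$ is equivalent to
$$\Psi^*W_\xi(\mathbf 1)=W_\xi(C)\quad\text{for all }\xi\in\Xi. \tag{5.3}$$

(a) Let $(X_v)$ be the solution. For each $v$, choose a pure automorphism of $B_v$ with matrix $\widetilde X_v$. For each $e=(d,g,v,v')$, Lemma 5.1(b) gives a pure automorphism of $B_e$ with
$$\sigma=\hat g^{-1}\widetilde X_v\hat g,\qquad\tau=\widetilde X_{v'}.$$
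Let $\Psi$ be the automorphism of $F$ given by Lemma 4.1. Take $c\in W_\xi(\mathbf 1)$ and put $c'=\Psi^*c$. Then $c'$ vanishes on $F_\ell$, and:

* for $\xi=\xi_d$, we have $c'_e=c_v\hat g\,\hat g^{-1}\widetilde X_v\hat g=c'_v\hat g$;
* for $\xi=\zeta$, we have $c'_e=c_{v'}\widetilde X_{v'}=c'_{v'}$;
* for the other $\xi$ and each input variable $v$, the vector $c'_v=c_v\widetilde C_v$ is a multiple of $w_\xi\widetilde C_v$.

So $c'\in W_\xi(C)$. The dimensions agree, so (5.3) holds.

(b) Inner automorphisms of $F$ act trivially on $H_1(F)$, so we may normalize $\Psi$ as in Lemma 4.2. For $c\in\mathcal H_\xi(E)$, the classes $(\Psi^*c)|_{E_0}$ and $\theta^*(c|_{E_0})$ agree on $R$, and so they are equal. By (5.1),
$$(\Psi^*c)|_B=\xi^{\chi(h_B)}\,\theta_B^*(c|_B)\qquad\text{for each block }B. \tag{5.4}$$
Let $X_v\in\mathrm{PGL}_2(\mathbb Z)$ be the class of the abelianization matrix of $\theta_{B_v}$.

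Fix an equation $e=(d,g,v,v')$ and put $\beta=\theta_{B_e}$, which is pure. As $c$ ranges over $W_{\xi_d}(\mathbf 1)$, the vector $c_v$ takes all values. So (5.3) and (5.4) give
$$g[\sigma(\beta)]=X_vg.$$
The same argument for $\xi=\zeta$ gives $[\tau(\beta)]=X_{v'}$. By Lemma 5.1(a),
$$g^{-1}X_vg\in G_d\qquad\text{and}\qquad f_d(g^{-1}X_vg)=X_{v'}.$$
Thus every equation holds. Every variable occurs in an equation, so every $X_v$ lies in $G$.

Finally, let $v$ be an input variable. By (5.3) and (5.4) for $\xi=1,-1,\eta$, the projective transformations $X_v$ and $C_v$ agree on the three distinct lines spanned by the $w_\xi$. Hence $X_v=C_v$. ∎

## 6. Proofs of the main results

### Proof of Theorem B

Take the system and the inputs $C(k)$ of Proposition 3.1. Let $n\ge n_0$ and $m\ge m_1+3$. Carry out Sections 4 and 5 with $\ell=n-n_0$, so that $F\cong F_n$.

For an input $C$, compute an identification $H_1(F;\mathbb Z)/L(C)\cong\mathbb Z^{m_1}$. Let $\pi_C\colon F\to\mathbb Z^{m_1}$ be the resulting surjection. Let $\varphi_C\in\mathrm{GL}_{m_1}(\mathbb Z)$ be induced by $\varphi$, so that $\pi_C\varphi=\varphi_C\pi_C$ and $\varphi_C^{12}=1$.

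Fix $P\in\mathrm{GL}_{m-m_1}(\mathbb Z)$. Define an automorphism of $A=F\times\mathbb Z^{m_1}\times\mathbb Z^{m-m_1}$ by
$$\Phi_C(f,z,y)=\big(\varphi(f),\ \varphi_C(z+\pi_C(f)),\ Py\big).$$
By induction,
$$\Phi_C^{\,j}(f,z,y)=\big(\varphi^j(f),\ \varphi_C^j(z+j\pi_C(f)),\ P^jy\big). \tag{6.1}$$
Put $\Phi=\Phi_{\mathbf 1}$ and $\Phi_k=\Phi_{C(k)}$. This sequence is computable. Below, $C$ stands for $C(k)$.

**(1) implies (2).** Let $k\in S$. Propositions 3.1(a) and 5.2(a) give $\Psi$ commuting with $\varphi$ such that $\Psi_*L(C)=L(\mathbf 1)$. It induces $\overline\Psi\in\mathrm{GL}_{m_1}(\mathbb Z)$ with
$$\overline\Psi\pi_C=\pi_{\mathbf 1}\Psi,\qquad\overline\Psi\varphi_C=\varphi_{\mathbf 1}\overline\Psi.$$
Then $\Psi\times\overline\Psi\times\mathrm{id}$ conjugates $\Phi_k$ to $\Phi$.

**(2) implies (3) and (4).** This is immediate.

**(3) implies (1).** Suppose that $\Theta\in\mathrm{Aut}(A)$ conjugates $\Phi_k$ to $\Phi$ in $\mathrm{Out}(A)$. It preserves the centre $\mathbb Z^m$, so it induces an automorphism $\Psi$ of $F$. This automorphism commutes with $\varphi$ in $\mathrm{Out}(F)$.

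By (6.1), $\Phi_C^{12}$ acts on $H_1(A)$ by
$$(h,z,y)\mapsto(h,\ z+12\pi_C(h),\ P^{12}y).$$
The fixed subgroup of this map projects onto $L(C)\subseteq H_1(F)$. The same holds with $\mathbf 1$ in place of $C$. Hence $\Psi_*L(C)=L(\mathbf 1)$, and Propositions 5.2(b) and 3.1(b) give $k\in S$.

So (1), (2) and (3) are equivalent for every choice of $P$. Taking $P=I$ and using (6.1) proves the last sentence of Theorem B.

**(4) implies (3), for a suitable $P$.** Let $P$ be the direct sum of the companion matrix of $x^3-x-1$ and an identity matrix. The quotient of $A\rtimes_{\Phi_C}\mathbb Z$ by $\mathbb Z^m$ is the group $H=F\rtimes_\varphi\mathbb Z$ of Lemma 4.2.

An abelian normal subgroup of $H$ meets $F$ trivially, so it centralizes $F$. The group $F$ is nonabelian. It fixes no vertex of $\mathcal T$, because $R$ fixes only $o$ and $Y_1$ does not fix $o$. By Step 2 of the proof of Lemma 4.2, no nontrivial element of $H$ centralizes $F$.

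Therefore $\mathbb Z^m$ is the largest abelian normal subgroup of $A\rtimes_{\Phi_C}\mathbb Z$. Its centralizer is $A$, since $P$ has infinite order. The same holds for $\Phi$. So an isomorphism as in (4) preserves $A$, and $\Phi_k$ is conjugate in $\mathrm{Out}(A)$ to $\Phi$ or to $\Phi^{-1}$.

On the centre of $A$, the automorphism $\Phi_k$ has exactly one eigenvalue of modulus greater than $1$, whereas $\Phi^{-1}$ has two. This excludes $\Phi^{-1}$, so (3) holds. ∎

This proves Theorem B, and with it Theorem A.

### Proof of Corollary C

Extend $\Phi_k$ and $\Phi$ by the identity on $A'$. If $k\in S$, the extensions are conjugate in $\mathrm{Aut}(A*A')$.

Conversely, suppose that $\Theta$ conjugates the first extension to the second in $\mathrm{Out}(A*A')$. The group $A$ is freely indecomposable and not cyclic. By the Kurosh theorem, $\Theta(A)$ is conjugate either to $A$ or to a subgroup of $A'$. The second case is impossible, because $\Phi_k$ acts nontrivially on $H_1(A)$, while the extension of $\Phi$ acts trivially on $H_1(A')$.

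We may therefore assume that $\Theta(A)=A$. Since $A$ is its own normalizer, $\Phi_k$ and $\Phi$ are conjugate in $\mathrm{Out}(A)$. Hence $k\in S$. ∎

## References

[AC] S. Aanderaa and D. E. Cohen, *Modular machines, the word problem for finitely presented groups and Collins' theorem*, in Word Problems II, North-Holland, 1980.

[AM] N. Andrew and A. Martino, *Centralisers of linear growth automorphisms of free groups*, Math. Proc. Cambridge Philos. Soc. (2024).

[Ar] E. Artin, *Theory of braids*, Ann. of Math. 48 (1947).

[BCV] C. Bregman, R. Charney and K. Vogtmann, *Outer space for RAAGs*, Duke Math. J. 172 (2023).

[Be] C. H. Bennett, *Logical reversibility of computation*, IBM J. Res. Develop. 17 (1973).

[BMV] O. Bogopolski, A. Martino and E. Ventura, *Orbit decidability and the conjugacy problem for some extensions of groups*, Trans. Amer. Math. Soc. 362 (2010).

[Br] M. R. Bridson, *On the subgroups of right angled Artin groups and mapping class groups*, arXiv:1205.5416.

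[BV] M. R. Bridson and K. Vogtmann, *Automorphism groups of free groups, surface groups and free abelian groups*, arXiv:math/0507612.

[Ca] A. Carvalho, *The Post Correspondence Problem for free groups is undecidable*, arXiv:2607.13951.

[CL] M. M. Cohen and M. Lustig, *The conjugacy problem for Dehn twist automorphisms of free groups*, Comment. Math. Helv. 74 (1999).

[Co] J. H. Conway, *Unpredictable iterations*, Proc. Number Theory Conference, Boulder, 1972.

[CV] R. Charney and K. Vogtmann, *Subgroups and quotients of automorphism groups of RAAGs*, arXiv:0909.2444.

[Da] M. B. Day, *Full-featured peak reduction in right-angled Artin groups*, Algebr. Geom. Topol. 14 (2014).

[DFMT] F. Dahmani, S. Francaviglia, A. Martino and N. Touikan, *The conjugacy problem for $\mathrm{Out}(F_3)$*, arXiv:2311.04010.

[FH] M. Feighn and M. Handel, *The conjugacy problem for UPG elements of $\mathrm{Out}(F_n)$*, Geom. Topol. (2025).

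[GL] V. Guirardel and G. Levitt, *JSJ decompositions of groups*, Astérisque 395 (2017).

[GS] F. Grunewald and D. Segal, *Some general algorithms. I: Arithmetic groups*, Ann. of Math. 112 (1980).

[HLM] N. Haubold, M. Lohrey and C. Mathissen, *Compressed conjugacy and the word problem for outer automorphism groups of graph groups*, Developments in Language Theory, 2010.

[Ho] C. Horbez, *The Tits alternative for the automorphism group of a free product*, arXiv:1408.0546.

[KLV] S. Krstić, M. Lustig and K. Vogtmann, *An equivariant Whitehead algorithm and conjugacy for roots of Dehn twist automorphisms*, Proc. Edinburgh Math. Soc. 44 (2001).

[Mh] K. A. Mihailova, *The occurrence problem for direct products of groups*, Dokl. Akad. Nauk SSSR 119 (1958).

[Mn] A. Minasyan, *Hereditary conjugacy separability of right angled Artin groups and its applications*, Groups Geom. Dyn. 6 (2012).

[Mo] K. Morita, *Universality of a reversible two-counter machine*, Theoret. Comput. Sci. 168 (1996).

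[Ms] M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.

[WKS] A. Y. Weiss Behar, C. Karpinski and B. Som, *Conjugacy problem for Dehn twists of free products of free abelian groups*, arXiv:2606.02558.
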